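\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Arr}{Arr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
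\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Stability conditions on complex tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every complex torus $X$, algebraic or not, carries a Bridgeland stability condition with central charge $-\int_X e^{-B-i\omega}\ch$, for every K\"ahler class $\omega$ and every real $(1,1)$-class $B$. It satisfies the support property for the full Chern character, and all points are stable. As a consequence, every closed analytic subspace of a complex torus has a stability condition. The proof uses constant families of $t$-structures whose base is a finite von Neumann algebra. With such coefficients $X$ can be compared with a power of an elliptic curve. The truncations are then brought back to coherent sheaves by means of compact operators.
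\end{abstract}
\maketitle

\centerline{\sc Introduction}
\medskip

Polishchuk's paper \cite{P} provides three tools for working with $t$-structures: constant families (begun in \cite{AP}), induction along a functor, and invariance under connected groups. They have since led to the solution of the existence problem for stability conditions \cite{Br1} in projective geometry. Liu \cite{Liu} used constant families to treat products with curves. Starting from powers of an elliptic curve, Li \cite{Li} induced stability conditions on all smooth complex projective varieties. Projective families and moduli spaces are treated in \cite{L+}.

Stability conditions are expected to depend on a complexified K\"ahler class, which need not have anything to do with an ample line bundle. The constructions above, however, need a projective embedding. Already a complex torus may have no curves and no divisors, and its coherent sheaves may have no locally free resolutions \cite{V}. The closest earlier results in the analytic setting concern generic K3 surfaces \cite{HMS} and generic tori \cite{Me}, and rely on the scarcity of sheaves there. For abelian surfaces and threefolds see \cite{Br2}, \cite{MP}, \cite{BMS}.

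In this paper we solve the existence problem for all complex tori. We show that {\it for every complex torus $X$, every K\"ahler class $\omega$ and every $B\in H^{1,1}(X,\R)$, the function $-\int_Xe^{-B-i\omega}\ch$ is the central charge of a stability condition with the full support property} (Theorem \ref{main}). There is no restriction on the dimension, the periods or the volume. We deduce that every closed analytic subspace of a torus has a stability condition (Corollary \ref{sub}). The case of an arbitrary compact K\"ahler manifold is not settled here.

The idea is that $X$ has the same universal cover as $Y=C^n$, where $C$ is an elliptic curve. In general there is no useful coherent kernel on $X\times Y$. There are, however, projectively flat kernels of infinite rank that have finite rank over a von Neumann algebra, like the bundles used in \cite{At}, \cite{Gr}. Such a kernel gives a functor $\Phi$ from sheaves on $X$ to sheaves on $Y$ with operator coefficients, and we induce the stability condition along $\Phi$. This takes three steps.

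First, we need stability with operator coefficients on $Y$, where Harder--Narasimhan filtrations become continuous. We build it from copies of the quiver $A_2$. (For ordinary stability conditions on categories of arrows see \cite{Ka}, \cite{MRR}; finite-dimensional algebras enter in a related way in \cite{L+}.) Its functoriality comes from a maximum principle in the spirit of the Riesz--Thorin theorem (Theorem \ref{interp}).

Second, truncations have to be lifted from $Y$ to $X$. The induction theorem of \cite{P} does not apply, because going from $X$ to $Y$ and back replaces an object by the average of all its translates and flat twists. We get around this with a resolution of the identity functor by transforms that do not notice the averaging (Proposition \ref{step}).

Third, the coefficients have to be removed. Comparing two independent copies of a truncation produces a Hilbert--Schmidt endomorphism, and a spectral summand of this endomorphism is coherent (Proposition \ref{riesz}).

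\medskip
\noindent{\it Notation}. We write $D(X)$ for the derived category of bounded complexes with coherent cohomology. Triangulated categories and exact functors are $\C$-linear and come with dg enhancements. Extensions may be iterated. An {\it algebra} is a von Neumann algebra with a faithful normal tracial state $\tr$, and tensor products of algebras are von Neumann tensor products. The letter $K$ denotes various positive constants.

\section{Continuous stability conditions}

\subsection{Preliminary remarks on mass}\label{prelim}

\begin{defi}
A {\it continuous stability condition} on $\DD$ consists of a homomorphism $Z:K_0(\DD)\to\C$ and bounded $t$-structures $(\DD_{>\theta},\DD_{\le\theta+1})$, $\theta\in\R$, with the following properties. The category $\DD_{>\theta}$ decreases as $\theta$ grows, $\DD_{>\theta+1}=\DD_{>\theta}[1]$, and $Z$ maps the nonzero objects of the heart $\DD_{(\theta,\theta+1]}$ to $\R_{>0}\,e^{i\pi(\theta,\theta+1]}$.
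\end{defi}

We denote truncations by $F_{>\theta}$, $F_{\le\theta}$ and cohomology functors by $H^i_\theta$, and we set $w_\theta=\im(e^{-i\pi\theta}Z)$. {\it Rescaling} means multiplying $Z$ by a nonzero number and shifting $\theta$ accordingly.

The increment of $\theta\mapsto Z(F_{\le\theta})$ over a short interval $(a,b]$ lies in the sector of phases $(a,b]$. Hence its derivative is $e^{i\pi\theta}\mu_F$ for a finite positive measure $\mu_F$, which is nonzero if $F\ne0$. The points of the support of $\mu_F$ are the {\it phases} of $F$. An object lies in $\DD_{\le\theta}$ iff its phases are $\le\theta$. As in \cite{DHKK}, \cite{Ik}, put
$$m_t(F)=\int e^{t\phi}d\mu_F(\phi),\qquad m=m_0 .$$
The function $\rho_\theta(F)=w_\theta(H^0_\theta F)=\int_\theta^{\theta+1}\sin\pi(\phi-\theta)\,d\mu_F$ is subadditive in exact triangles, and
\begin{equation}\label{rho}
m_t(F)=c_t\int_\R e^{t\theta}\rho_\theta(F)\,d\theta
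\end{equation}
for some $c_t>0$. So $m_t$ is subadditive too.

We call $\DD$ {\it complete} if the following holds. Every direct (resp., inverse) sequence $(F_k)$, with uniformly bounded phases and with cones of summable mass, has a colimit (resp., limit) $F$, and the masses of the cones of the structure maps tend to $0$. Subadditivity of $\rho_\theta$ shows that if all $F_k$ have phases in $[a,b]$, then so does $F$.

In a complete category an object $F\in\DD_{>\theta}$ has no atom at $\theta$. Indeed, the colimit of the $F_{\le\theta+1/k}$ lies in $\DD_{>\theta}\cap\DD_{\le\theta}=0$. Thus truncating an object restricts its measure.

An exact functor $G$ has {\it amplitude} $\le\delta$ if $m(GF)\le Km(F)$ and $G$ takes objects with phases in $[a,b]$ to objects with phases in $[a-\delta,b+\delta]$. Cutting $F$ into thin slices, we see that this is equivalent to
$$\|G\|_t:=\sup_{F\neq 0}\,m_t(GF)/m_t(F)\le Ke^{\delta|t|}\quad\text{for all }t\in\R .$$
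A functor of amplitude $0$ between complete categories is $t$-exact for every $\theta$: if $F\in\DD_{>\theta}$, then $(GF)_{\le\theta}=(G(F_{\le\theta+\eps}))_{\le\theta}$ has arbitrarily small mass.

We will use the monadic form of \cite[Theorem 2.1.2, Corollary 2.2.2]{P}. Suppose that an exact monad $M$ on $\DD$ preserves every $\DD_{>\theta}$. Then the $t$-structures lift to $M$-modules, and the forgetful functor is $t$-exact. The reason is that an action on $F$ restricts canonically to $F_{>\theta}$, since there are no morphisms of degree $\le 0$ from $M^k(F_{>\theta})$ to $F_{\le\theta}$.

\subsection{The category of arrows}

Let $\DD$ be complete, and let $\Arr(\DD)=\DD\otimes D^b(A_2)$ be the category of arrows $F=(F_1\to F_0)$. It has the autoequivalence $R(F)=(F_0\to\cone(F_1\to F_0))$. For $\zeta=|\zeta|e^{i\pi\alpha}$ with $0<\alpha<1$, set $c=\cos(\pi\alpha/2)$ and
$$Z_\zeta(F)=Z(F_0)+\zeta Z(F_1),\qquad |F|_t=m_t(F_0)+|\zeta|e^{t\alpha}m_t(F_1).$$

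\begin{prop}\label{arr}
There is a unique continuous stability condition $\sigma_\zeta$ on $\Arr(\DD)$ with central charge $Z_\zeta$ for which $A\mapsto(0\to A)$ and $A\mapsto(A\to0)$ are $t$-exact after shifting $\theta$ by $0$ and by $\alpha$, respectively. It has the following properties.

\noindent (i) We have $ce^{-\alpha|t|}|F|_t\le m_t(F)\le|F|_t$. In particular, $\sigma_\zeta$ is complete.

\noindent (ii) Locally in $\zeta$, passing from $\sigma_\zeta$ to $\sigma_{\zeta'}$ moves phases by at most $K|\zeta-\zeta'|$.

\noindent (iii) The pull-back of $\sigma_\zeta$ by $R$ is $\sigma_{-1/(1+\zeta)}$, rescaled by $1+\zeta$.
\end{prop}

\begin{proof}
{\it Step 1: the $t$-structures}. Fix $\theta$. Put $w=\im(e^{-i\pi\theta}Z_\zeta)$, and let $\BB_\theta$ be the abelian category of arrows in $\DD_{(\theta-1,\theta]}$. We write $G^{>s}$ for the componentwise truncation. We claim that
$$\TT=\{w>0\text{ on all nonzero quotients}\},\quad \FF=\{w\le0\text{ on all subobjects}\}$$
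is a torsion pair in $\BB_\theta$.

Given $F\in\BB_\theta$, let $L$ be the set of subobjects whose components have phases in $[\theta-\alpha,\theta]$. It is closed under sums. For any $G\subset F$ we have $G^{>\theta-\alpha}\in L$ and $w(G^{>\theta-\alpha})\ge w(G)$. The function
$$\ell(G)=\re\big(e^{-i\pi(\theta-\alpha/2)}(Z(G_0)+Z(G_1))\big)$$
is bounded on $L$ by $\ell(F^{>s})$, for $s$ slightly less than $\theta-\alpha$. For $G'\subset G$ in $L$, the total mass of the components of $G/G'$ is at most $\ell(G/G')/c$. So by completeness every monotone sequence in $L$ has a limit in $L$, and $w$ and $\ell$ pass to the limit.

Let $w^*=\sup_Lw$, and choose $G_k\in L$ with $w(G_k)\ge w^*-2^{-k}$. Since $w(G+G')+w(G\cap G')=w(G)+w(G')$, the value $w^*$ is attained on $\lim_k\lim_l(G_k+\dots+G_l)$. If $G,G'\in L$ attain it, then so does $(G\cap G')^{>\theta-\alpha}$. Hence there is a maximizer $T\in L$ with the least value of $\ell$. Then $T\in\TT$ and $F/T\in\FF$, which proves the claim.

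Define $\Arr(\DD)_{>\theta}$ by tilting, as the extension closure of $\Arr(\DD_{>\theta})$ and $\TT$. Then
\begin{equation}\label{sandwich}
\Arr(\DD_{>\theta})\subset\Arr(\DD)_{>\theta}\subset\Arr(\DD_{>\theta-\alpha}).
\end{equation}

{\it Step 2: an inequality}. Fix $\eta>0$ with $\alpha+2\eta<1$. Suppose that $I\in\FF$ has components with phases in $J=[\theta-\alpha-\eta,\theta]$. We claim that
\begin{equation}\label{key}
\re(e^{-i\pi\theta}Z_\zeta(I))\ge c|I|_0-K|w(I)| .
\end{equation}
The function $\kappa(\psi)=\tan\pi(\psi-\theta+\alpha/2)$ is bounded and increasing on $J$. For both $u=e^{i\pi(\psi-\theta)}$ and $u=e^{i\pi(\psi-\theta+\alpha)}$ we have
$$\re u+\kappa(\psi)\im u=c/\cos\pi(\psi-\theta+\alpha/2)\ge c .$$
Integrate the first of these against $\mu_{I_0}$ and the second against $|\zeta|\mu_{I_1}$, and add. After integration by parts, the terms containing $\kappa$ give
$$\kappa(\min J)\,w(I)+\int_J\kappa'(s)\,w(I^{>s})\,ds .$$
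Since $w(I^{>s})\le0$, we obtain \eqref{key}.

{\it Step 3: nesting}. Let $\theta'=\theta+\eps$ with $\eps>0$ small, and let $|\zeta'-\zeta|\le\eps/K'$ with $K'$ large. By \eqref{sandwich}, the $t$-structures for $(\theta,\zeta)$ and $(\theta',\zeta')$ are both tilts of $\BB_{\theta+\eta}$. Suppose that the second aisle is not contained in the first. Then some $I\ne0$ is torsion for the second tilt and torsion-free for the first. Thus $w(I)\le0<w'(I)$, so $w(I)=O(\eps)|I|_0$. Now \eqref{key} gives
$$w'(I)\le\big(-\pi c\,\eps+O(\eps^2)+O(|\zeta'-\zeta|)\big)|I|_0<0,$$
a contradiction. This proves that the aisles are nested, and also proves (ii).

A nonzero $I\in\Arr(\DD)_{(\theta-\eps,\theta]}$ satisfies $w_{\theta-\eps}(I)>0\ge w_\theta(I)$. So $Z_\zeta(I)$ has phase in $(\theta-\eps,\theta]$, and $\sigma_\zeta$ is a continuous stability condition. By \eqref{key}, $(1+O(\eps))|Z_\zeta(I)|\ge c|I|_0$. Summing over thin slices gives the lower bound in (i).

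{\it Step 4}. The two functors in the statement are $t$-exact by construction, and this gives the upper bound in (i). Any other stability condition with the stated properties satisfies \eqref{sandwich}. So its $t$-structure at $\theta$ is a tilt of $\BB_\theta$, with $w>0$ on nonzero torsion objects and $w\le0$ on torsion-free ones. This proves uniqueness.

Finally, consider the identity arrow $(A=A)$ in $\BB_\theta$. A subobject $G$ satisfies $w(G)\le w(G_1=G_1)$, and a quotient $Q$ satisfies $w(Q)\ge w(Q_1=Q_1)$. So $A\mapsto(A=A)$ is $t$-exact after shifting $\theta$ by $\arg(1+\zeta)/\pi$. Since $R$ sends $(0\to A)$ and $(A\to0)$ to $(A=A)$ and $(0\to A[1])$, part (iii) follows from uniqueness.
\end{proof}

\subsection{Interpolation}

A functor $\DD\to\DD'$ may create new subobjects of an arrow, so functoriality of $\sigma_\zeta$ is not formal. We prove it by varying $\zeta$. Write $m_{t,\zeta}$ for the mass of $\sigma_\zeta$. By Proposition \ref{arr}, $\log m_{t,\zeta}(F)$ is locally Lipschitz in $\zeta$, uniformly in $F\neq0$.

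\begin{lem}\label{sh1}
For $F\ne0$ the function $\log m_{t,\zeta}(F)$ is subharmonic in $\zeta$.
\end{lem}

\begin{proof}
Let $\sigma$ and $\sigma'$ be continuous stability conditions whose phases differ by less than $1/2$. Let $A=F_{>\theta}$ be the truncation for $\sigma$. On cohomology for $\sigma'$, the map $A\to F$ is an isomorphism in negative degrees and is injective in degree $0$. Moreover, $A$ has no cohomology in degrees $>1$. Hence the value of $w'_\theta$ on the $\sigma'$-truncation $F_{>\theta}$ is at least $w'_\theta(A)$.

Add these inequalities for $\theta$ and $\theta+1$, and use \eqref{rho}. We find that $m'_t(F)$ is bounded below by a real linear function of $Z'$, with equality for $\sigma'=\sigma$. Apply this to $\sigma=\sigma_{\zeta_0}$, taking for $\sigma'$ the rescaling of $\sigma_\zeta$ by $e^{a(\zeta-\zeta_0)}$, $a\in\C$. It follows that $e^{\re(b\zeta)}m_{t,\zeta}(F)$ is subharmonic for every $b\in\C$. This is Rad\'o's criterion for subharmonicity of the logarithm.
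\end{proof}

\begin{lem}\label{sh2}
Let $\nu_\zeta$ be nonnegative functions on the objects of $\Arr(\DD)$, subadditive in exact triangles. Suppose that for each $F$ either $\nu_\zeta(F)\equiv0$, or $\log\nu_\zeta(F)$ is subharmonic and locally Lipschitz, with constants independent of $F$. If
$$N(\zeta)=\sup_{F\ne0}\nu_\zeta(F)/m_{t,\zeta}(F)$$
is finite and nonzero, then $\log N$ is subharmonic.
\end{lem}

\begin{proof}
Fix $\zeta_0$ and omit it from the notation. Put $\dot Z=\partial Z_\zeta/\partial\zeta$, so that $|\dot Z|\le Km$. Call a sequence $(F^k)$ {\it extremal} if $\nu(F^k)/m_t(F^k)\to N$ and the diameter of the set of phases of $F^k$ tends to $0$. Extremal sequences exist, since we can cut objects into slices. The limit points of $\dot Z(F^k)/Z(F^k)$, over all extremal sequences, form a compact set $\Sigma\subset\C$. Choose an extreme point $y$ of its convex hull, and an extremal sequence for which this ratio tends to $y$.

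Let $|\zeta-\zeta_0|=r$ be small, and let $F=F^k$ with $k$ large. The $\zeta$-phases of $F$ lie within $O(r)$ of the phase $\phi$ of $Z_\zeta(F)$. Put $q_\zeta(F)=|Z_\zeta(F)|e^{t\phi}$; its logarithm is harmonic in $\zeta$. Let $A\to F\to A'$ be the $\sigma_\zeta$-truncation at $\phi$. From $e^{tx}=\cos\pi x+(t/\pi)\sin\pi x+O(x^2)$ we get
$$m_{t,\zeta}(F)/q_\zeta(F)\le1+Kr\,\im\big(Z_\zeta(A)/Z_\zeta(F)\big).$$
The triangle is a short exact sequence in a heart of $\sigma_{\zeta_0}$. So $\im(Z(A)/Z(F))\le o(1)$ as $k\to\infty$, and therefore
\begin{equation}\label{excess}
\frac{m_{t,\zeta}(F)}{q_\zeta(F)}\le1+Kr^2\Delta+o(1),\qquad
\Delta=\frac{|\dot Z(A)Z(F)-Z(A)\dot Z(F)|}{|Z(F)|^2}.
\end{equation}

We claim that $\limsup_k\sup_{|\zeta-\zeta_0|=r}\Delta\to0$ as $r\to0$. Otherwise $\Delta$ stays away from $0$ along a sequence with $r\to0$ and $k\to\infty$. Since $\Delta$ is unchanged when $A$ is replaced by $A'$, both objects carry a definite proportion of the mass of $F$. We have $m_t(A)+m_t(A')=(1+o(1))m_t(F)$ and $\nu(A)+\nu(A')\ge\nu(F)$, so both sequences are extremal. Then $y$ is a proper convex combination of two points of $\Sigma$ different from $y$. This is impossible.

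Now $\log\nu(F)\le\avg_r\log\nu_\zeta(F)\le\avg_r\log N+\avg_r\log m_{t,\zeta}(F)$, where $\avg_r$ is the mean over the circle. Using \eqref{excess} and letting $k\to\infty$, we obtain
$$\log N(\zeta_0)\le\avg_r\log N+o(r^2).$$
A continuous function with this property at every point is subharmonic, by the Blaschke--Privalov theorem.
\end{proof}

For an algebra $\MM$, let $\VV_\MM$ be the category of right Hilbert $\MM$-modules of finite von Neumann dimension, with affiliated operators as morphisms. It is a semisimple abelian category. Its finitely generated objects are the finitely generated projective modules over the ring $U(\MM)$ of affiliated operators, which is an Ore localization of $\MM$ (see \cite[Ch.~8]{Lu}). If $\MM$ is a factor, all objects are finitely generated.

A biexact pairing $\DD^{op}\times\DD'\to D^b(\VV_\MM)$ extends to arrows by tensoring with the $R\Hom$ of $D^b(A_2)$. We denote by $h$ the dimension of its $H^0$.

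\begin{thm}\label{interp}
Let $\DD$ and $\DD'$ be complete, and equip their categories of arrows with $\sigma_\zeta$.

\noindent (i) For an exact functor $G:\DD\to\DD'$ one has $\|\Arr(G)\|_t\le\|G\|_t$.

\noindent (ii) Suppose that a pairing satisfies $h(F,F')\le Km_{-t}(F)m_t(F')$ for all $t\ge0$, with $K$ independent of $t$. Then so does its extension to arrows, with another constant.
\end{thm}

\begin{proof}
Consider the three parameters $\zeta$, $-1/(1+\zeta)$, $-(1+\zeta)/\zeta$, which are related by $R$. Their angles $\alpha$ add up to $2$, so one of them is at most $2/3$. When $\zeta$ tends to a real point other than $0$ and $-1$, one of the angles tends to $0$. Both $\Arr(G)$ and $h$ are compatible with $R$, so we may apply Proposition \ref{arr}(i) with any of the three parameters.

(i) We may assume $0<\|G\|_t<\infty$. By the two lemmas, $\log\|\Arr(G)\|_t$ is subharmonic in $\zeta$. We have $\|\Arr(G)\|_t\le c^{-1}e^{\alpha|t|}\|G\|_t$ for each of the three angles. So this function is bounded above, and its boundary values are at most $\log\|G\|_t$ outside $0,-1,\infty$. The maximum principle gives the result.

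(ii) Let $N(\zeta)$ be the best constant for a given $t\ge0$. Applying Lemma \ref{sh2} first in $F$ and then in $F'$, we see that $\log N$ is subharmonic. We have
$$h(F,F')\le h(F_0,F_0')+h(F_1,F_1')+h(F_1,F_0'[-1]).$$
Hence $N(\zeta)\le Kc^{-2}e^{3t\alpha}\min(1,|\zeta|,|1+\zeta|)^{-2}$ for each of the three angles. So the subharmonic function
$$\log N(\zeta)+2\log\big|\zeta(1+\zeta)/(\zeta+i)^2\big|$$
is bounded above, and its boundary values outside $0,-1,\infty$ are bounded independently of $t$. Apply the maximum principle again.
\end{proof}

\section{Constant families over von Neumann algebras}

\subsection{Powers of the Fermat cubic}

A {\it base change} of degree $d$ is a normal unital $*$-homomorphism $\MM\to pM_k(\MM')p$, where $p$ is a projection, that multiplies the trace by $d>0$. It turns $\MM$-modules into $\MM'$-modules and multiplies dimensions by $d$. Every algebra embeds in a factor. So, passing to a corner, we can follow any base change by another one such that the composite is a trace-preserving embedding into a factor. Any two base changes of $\MM$ become isomorphic after further base changes: take the amalgamated free product.

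We give $D^b(\VV_\MM)$ the stability condition in which $\VV_\MM$ has phase $0$ and $Z=\dim$. It is complete, because a Hilbert sum with summable dimensions is both a product and a coproduct in $\VV_\MM$. For a smooth projective variety $Y$ put
$$\DD(Y,\MM)=D(Y)\otimes D^b(\VV_\MM).$$
This is the category of exact functors $D(Y)^{op}\to D^b(\VV_\MM)$. For $F$ over $\MM$ and $F'$ over $\MM'$ we set
\begin{equation}\label{h}
h(F,F')=\dim_{\MM^{op}\otimes\MM'}H^0(F^\vee\otimes F'),\qquad\chi(F,F')=\sum(-1)^ih(F,F'[i]).
\end{equation}
The two algebras are kept independent here, even when $\MM=\MM'$.

Let $C$ be the Fermat cubic curve, and fix a linear coordinate on its universal cover. For coordinates $v_j$ on a torus we write $\eta_j=\frac i2dv_j\wedge d\ov v_j$.

\begin{prop}\label{Y}
There are complete continuous stability conditions on the categories $\DD(C^n,\MM)$, and a number $z$ with $\im z>0$, with the following properties. The constants do not depend on the algebras.

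\noindent (i) Base changes are $t$-exact and multiply $\mu_F$ by their degree. We have $Z=\chi(\gamma,-)$ for a fixed $\gamma\in K_0(C^n)\otimes\C$, and $\ch(\gamma^\vee)$ is a nonzero multiple of $e^{-z\sum\eta_j}$.

\noindent (ii) For a suitable generator $A$ of $D(C^n)$, the mass $m(F)$ is comparable to $\sum_ih(A,F[i])$. If the terms with $i\notin[a,b]$ vanish, then $F$ has phases in $[-b-K,-a+K]$.

\noindent (iii) We have $h(F,F')\le Km_{-t}(F)m_t(F')$ for all $t\ge0$. In particular, $h(\DD_{>\theta},\DD_{\le\theta})=0$. Also, $h(\DD_{\le\theta},\DD_{>\theta+K})=0$.

\noindent (iv) If a functor $\DD(C,\MM)\to\DD(C,\MM')$ has amplitude $\le\delta$, then so does the functor obtained by applying it to one factor of $C^n$.
\end{prop}

\begin{proof}
Apply Proposition \ref{arr} repeatedly, with $\zeta=e^{2\pi i/3}$, to get a stability condition on $D^b(\VV_\MM)\otimes D^b(A_2)^{\otimes3n}$. By Theorem \ref{interp}(i) and the uniqueness in Proposition \ref{arr}, it does not depend on the order of the factors. The rotation $R_j$ of the $j$-th factor shifts phases by $1/3$.

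Let $\Gamma=(\Z/3)^2$ act diagonally on $C\subset\mathbb P^2$, and let $\pi:C\to[C/\Gamma]$ be the quotient. Both $D^b(A_2)^{\otimes3}$ and $D([C/\Gamma])$ are equivalent to the category of maximally graded matrix factorizations of $x_1^3+x_2^3+x_3^3$ (see \cite{Or}, \cite{Ue}, \cite{KLM}). The shift of grading by $\deg x_j$ corresponds to $R_j^2$. The twists by characters of $\Gamma$ are generated by the $R_j^2R_k^{-2}$, so they preserve phases. The monad $\pi_*\pi^*$ is the sum of these twists, and likewise for $C^n$. By section \ref{prelim}, we get a complete continuous stability condition on $\DD(C^n,\MM)$ for which $\pi_*$ preserves measures.

For $n=1$ and $\MM=\C$, masses of nonzero objects are bounded below, so this is an ordinary numerical stability condition on $C$. By \cite[Theorem 9.1]{Br1} it is slope stability with relabelled phases. This gives $z$, and the formula for $Z$ follows by multiplicativity.

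The assertion on base changes follows from Theorem \ref{interp}(i). Part (ii) follows from Proposition \ref{arr}(i), with $A$ the pull-back of the projective generator. Since $h(F,F')\le h(\pi_*F,\pi_*F')$, part (iii) follows from Theorem \ref{interp}(ii) and the finiteness of the global dimension of $A_2^{\otimes3n}$.

For (iv), construct a stability condition on $\DD(C,\MM)\otimes D^b(A_2)^{\otimes(3n-3)}$ starting from $\DD(C,\MM)$. By Theorem \ref{interp}(i), push-forward in the first factor preserves measures. Hence so does the push-forward from $\DD(C^n,\MM)$ to this category. The latter commutes with the given functor, and we apply Theorem \ref{interp}(i) once more.
\end{proof}

\subsection{Cohesive modules}\label{coh}

Let $X$ be a complex torus. We denote by $\CC(X,\MM)$ the category of cohesive modules \cite{Bl} over the Dolbeault algebra of $X$ with values in $\MM$. An object is a finite graded smooth bundle of finitely generated projective $\MM$-modules, with a flat $\ov\partial$-superconnection. We have $\CC(X,\C)=D(X)$, and Chern characters of its objects lie in $\bigoplus H^{p,p}$ (see \cite{Bl}, \cite{BSW}). Pull-backs, duals, base changes and tensor products are defined in the obvious way; the last of these multiply the algebras. We write $E_\MM$ for a base change of $E$. We recall the analytic facts that we need.

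{\it Finiteness}. Suppose that the fibers are allowed to be Hilbert $C^*$-modules over $\MM$, and that the fiberwise differential $d$ satisfies $ds+sd=1+(\text{compact})$ for some smooth $s$. Modulo operators of finite rank the right-hand side is invertible, so we can arrange that $ds+sd=1+(\text{finite rank})$. Then the object is homotopy equivalent to a cohesive module \cite[\S3.2]{Bl}. On a noncompact manifold this holds over relatively compact open sets.

{\it Direct images}. By the elliptic theory of \cite{MF}, the above applies to the Sobolev completion of the relative Dolbeault complex of a projection $X_1\times X_2\to X_1$. So direct images exist, and they satisfy base change, the projection formula and Serre duality. Thus a kernel over $\NN$ defines functors $\CC(X_1,\MM)\to\CC(X_2,\MM\otimes\NN)$ for all $\MM$, and composition is given by convolution. In particular, the Poincar\'e bundle $\PP$ defines equivalences $S:\CC(X,\MM)\to\CC(X^\vee,\MM)$, because Mukai's inversion formula is an identity of coherent kernels (see \cite{Mu}, and \cite{BBP} for complex tori). We define $h$ and $\chi$ on $X$ by \eqref{h}.

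{\it The algebraic case}. If $Y$ is projective, its diagonal is a summand of an extension of exterior products. So, up to summands, $\CC(Y,\MM)$ is the category of algebraic perfect complexes with coefficients in $\MM$. Inverting the non-zero-divisors of $\MM$ gives a functor to $\DD(Y,\MM)$. Let $\ov\CC(Y,\MM)$ be the idempotent completion of the quotient by its kernel. By the localization theorem \cite{Ne}, $\ov\CC(Y,\MM)$ is the full subcategory of $\DD(Y,\MM)$ formed by the functors with finitely generated values.

Two integral functors are called {\it equivalent}, $\Theta\sim\Theta'$, if they become isomorphic after base changes of the algebras of their kernels. This relation is transitive and compatible with composition.

\subsection{Standard transforms}

Let $H$ be any Hermitian form on the universal cover $V$ of a torus $V/\Lambda$. Let $L_H$ be the trivial line bundle on $V$ with the metric $e^{-\pi H(v,v)}$. Translations lift to isometries $t_v$ of $L_H$, which form a projective representation of $V$. Let $u$ be a projective unitary representation of $\Lambda$, with the opposite multiplier, on a nonzero finitely generated projective $\NN$-module. The quotient by the action $t_\lambda\otimes u_\lambda$ is called a {\it standard bundle of form} $H$.

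The {\it universal} standard bundle is obtained from the twisted group von Neumann algebra of $\Lambda$, acting on itself. A standard bundle is {\it regular} if $u_\lambda$ has trace zero for all $\lambda\neq0$. Equivalently, it is a base change of the universal one. Translating a standard bundle amounts to twisting it by a flat unitary line bundle. For the universal bundle, such a twist amounts to an automorphism of the algebra.

By the $L^2$-index theorem (\cite{At}, \cite{Gr}, \cite{Sch}), for a standard bundle $\LL$ of rank $r$ and $E\in D(V/\Lambda)$, the Euler characteristic of $\LL\otimes E$ is $r\int e^{c_1(H)}\ch(E)$. Here $c_1(H)$ is the Chern form of $L_H$.

\begin{lem}\label{push}
Let $\LL$ be a standard bundle of form $H$ on $X_1\times X_2$, where $X_j=V_j/\Lambda_j$. Suppose that $H|_{V_2}$ is nondegenerate, with $q$ negative eigenvalues. Then $p_{1*}\LL[q]$ is a standard bundle whose form is the restriction of $H$ to $V_2^\perp\simeq V_1$.
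\end{lem}

\begin{proof}
The bundle $L_H$ is an exterior product on $V_2^\perp\times V_2$. So the pull-back of $p_{1*}\LL$ to $V_1$ is the tensor product of the line bundle of $H|_{V_2^\perp}$ with $R\Gamma(X_2,\LL|_{X_2})$. The Laplacian on $X_2$ is a sum of harmonic oscillators. It has a spectral gap, and it has a kernel only in degree $q$. This kernel is nonzero by the index theorem, and $\Lambda_1$ acts on it by unitary operators.
\end{proof}

From now on our $n$-dimensional tori come with linear coordinates, and dual tori with the dual coordinates. A {\it standard transform} is a shift of an integral functor whose kernel is a standard bundle of form
$$\sum_j\big(a_j|v_j|^2+2b_j\re(v_j\ov{v'_j})+c_j|v_j'|^2\big),\qquad a_j,b_j,c_j\in\R,\quad b_j\ne0.$$
For example, $S$ is standard. By Lemma \ref{push}, such a transform sends a standard bundle of form $\sum s_j|v_j|^2$ with $s_j\neq-a_j$ to a shift of a standard bundle of the same type. The number $s_j$ is replaced by its image under
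$$g_j=-\frac1{b_j}\begin{pmatrix}c_j&a_jc_j-b_j^2\\1&a_j\end{pmatrix}\in SL_2(\R).$$
Assign to the shift by $k$ of such a bundle the {\it grade} $k+\frac1\pi\sum\arctan s_j$. The change of grade extends to a continuous function $f$ of $s\in\mathbb P^1(\R)^n$, since the jumps of $\arctan$ are cancelled by the jumps of $q$. The pairs $(g,f)$ belong to a covering group $\G$ of $SL_2(\R)^n$ (compare \cite{P2}). We call $[\Theta]=(g,f)$ the {\it symbol} of the transform $\Theta$. It determines the form and the shift, and it depends continuously on the form. The symbols that occur are those for which all $g_j$ have nonzero lower left entries. We call them {\it generic}.

The dual kernel, shifted by $n$, defines a standard transform $\Theta^*$ in the opposite direction, with symbol $[\Theta]^{-1}$. By Serre duality, $h(\Theta F,F')=h(F,\Theta^*F')$ and $h(F',\Theta F)=h(\Theta^*F',F)$. Two regular standard transforms with the same symbol are equivalent.

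\begin{lem}\label{comp}
If $[\Theta'][\Theta]$ is generic, then $\Theta'\Theta$ is a standard transform with this symbol. It is regular if one of the two factors is regular.
\end{lem}

\begin{proof}
The first assertion follows from Lemma \ref{push}: with $e=c+a'$, the new coefficients are $a-b^2/e$, $-bb'/e$ and $c'-b'^2/e$. For the second, we may assume that one factor is universal. Using a translation in the middle variable, any flat twist of the composite kernel can be moved to this factor. There it becomes an automorphism of the algebra. Isomorphisms of standard bundles of the same form are constant on the universal cover, by Liouville's theorem. So the function $\lambda\mapsto\tr u_\lambda$ of the composite kernel is unchanged by multiplication with any character. It therefore vanishes for $\lambda\ne0$.
\end{proof}

\begin{prop}\label{thin}
For every $\delta>0$, a universal standard transform from $C^n$ to itself with symbol close enough to $1$ has amplitude $\le\delta$ on all $\DD(C^n,\MM)$.
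\end{prop}

\begin{proof}
The kernel is an exterior product, so by Proposition \ref{Y}(iv) we may take $n=1$. The bound on masses follows from Proposition \ref{Y}(ii), because the kernel is a summand of an extension of exterior products.

Let $A$ run over the shifts of ordinary stable bundles on $C$, with finitely many slopes omitted. We claim that $F$ has phases $\le\theta$ iff $h(A,F)=0$ for all $A$ of phase $>\theta$. One direction is Proposition \ref{Y}(iii). For the other, note that for any $F'$ the homomorphism $\chi(-,F')$ is bounded on $\Pic^0(C)$. So it depends only on rank and degree. Hence, as for ordinary complexes, $\chi(A,F')$ is a positive multiple of $\im(\ov{Z(A)}Z(F'))$. Suppose that the top phase $\phi^+$ of $F$ exceeds $\theta$. Choose $A$ of phase $\psi$ with $\max(\theta,\phi^+-1)<\psi<\phi^+$. By Proposition \ref{Y}(iii) and Serre duality,
$$h(A,F)\ge h(A,F_{>\psi})=\chi(A,F_{>\psi})>0 .$$
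In the same way, $F$ has phases $\ge\theta$ iff $h(F,A)=0$ for all $A$ of phase $<\theta$.

Stable bundles on $C$ are standard. By these two criteria and Lemma \ref{push}, every shifted standard bundle has a single phase, which is a uniformly continuous function of its grade. So if $[\Theta]$ is close to $1$, the phase of $\Theta^*A$ is within $\delta$ of that of $A$. Now apply the criteria to $\Theta F$ and use adjunction.
\end{proof}

\begin{lem}\label{gen}
Let $H$ be a positive form on a torus $X'$ of dimension $d$. Let $P\in\CC(X',\MM)$ be concentrated in degrees $[-l,0]$. After a base change, there are regular standard bundles $\LL_j$, whose forms are negative multiples of $H$, with the following properties. There is a morphism $\LL_0\to P$ that is surjective on $H^0$ of all fibers, and $P$ is a summand of an extension of the $\LL_j[j]$, $0\le j\le l+d$.
\end{lem}

\begin{proof}
Let $x\in X'$, and let $\LL$ be universal of form $kH$. The Dirac operator of $P\otimes I_x\otimes\LL$ is a bounded perturbation of a usual one, with a bound independent of $k$. Elements of positive total degree are forms of positive degree. So the Bochner estimate gives $H^1(P\otimes I_x\otimes\LL)=0$ for $k\gg0$. Thus generators of $H^0(P_x)$ extend to sections of $P\otimes\LL$. Lift these sections to the universal cover and apply the trace of the algebra of $\LL$. We get closed sections of $P\otimes L_{kH}$, bounded together with their derivatives, that generate $H^0$ of the fibers near $x$.

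Multiply them by the Gaussian section of $L_{(k'-k)H}$ centered at a point $x'$ near $x$, and sum over the lattice. This gives morphisms to $P$ from the universal bundle of form $-k'H$. For $k'\gg0$ the terms with $\lambda\ne0$ are negligible at $x'$, uniformly in $x'$. By compactness, we obtain $\LL_0\to P$.

The cone of this morphism is equivalent to an object concentrated in degrees $\le-1$, so we can iterate. After $l+d+1$ steps, the morphism from $P$ to the remaining cone vanishes for degree reasons.
\end{proof}

\section{Induced $t$-structures on a complex torus}

\subsection{Phases on $X$}\label{setup}

Let $X$ be a complex torus of dimension $n\ge1$, with classes $B$ and $\omega$ as in the introduction. Choose coordinates in which $B+i\omega=\sum z_j\eta_j$, so that $\im z_j>0$. Put $Y=C^n$. Let $\Phi$ be a universal standard transform from $X$ to $Y$ with $g_j(z_j)=z$, and let $\NN$ be its algebra.

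Each $g_j$ can be chosen on a circle. For a general choice, all $a_j$ and $c_j$ are nonzero and $\NN$ is a factor. To see the latter, recall that the center of $\NN$ is spanned by the lattice vectors $\lambda$ for which $\im H(\lambda,-)$ is integral on the lattice. For $\lambda\ne0$ this functional depends rationally on $g$. It is not constant, since $g_j\mapsto-g_j$ changes the sign of $b_j$. So it is integral only on a null set. We fix a general choice.

Integrating $e^{c_1(H)-z\sum\eta_j'}$ over $Y$ gives a nonzero multiple of $\prod(1-z_j\eta_j)$. So the index theorem and Proposition \ref{Y}(i) give
\begin{equation}\label{charge}
Z(\Phi E)=\mathrm{const}\cdot\int_Xe^{-B-i\omega}\ch(E)\quad\text{for }E\in D(X),
\end{equation}
with a nonzero constant.

For $F\in\CC(X,\MM)$ we define $\mu_F=\mu_{\Phi F}$, and we speak of the phases and the mass of $F$ accordingly. Let $\ov\CC(X,\MM)$ be the idempotent completion of the quotient by the objects of mass zero. Then $\Phi$ maps $\ov\CC(X,\MM)$ to $\ov\CC(Y,\MM\otimes\NN)$.

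\begin{lem}\label{near}
For every $\delta>0$ there is a symmetric neighborhood $\Omega_\delta$ of $1$ in $\G$ with the following properties. Here $G$ stands for an integral functor on $Y$ of amplitude $\le\delta$.

\noindent (i) If $\Phi'$, $\Phi''$ are regular standard transforms from $X$ to $Y$ and $[\Phi''][\Phi']^{-1}\in\Omega_\delta$, then $\Phi''\sim G\Phi'$.

\noindent (ii) If $\Psi$ is a regular standard transform from $Y$ to $X$ and $[\Phi][\Psi]\in\Omega_\delta$, then $\Phi\Psi\sim G$. In particular, $\Psi$ descends to the categories $\ov\CC$, and $\Phi\Phi^*$ is $t$-exact.
\end{lem}

\begin{proof}
Write the given element of $\G$ as $[G_2][G_1]$, where $G_1$ and $G_2$ are general universal transforms with symbols close to $1$. Put $G=G_2G_1$ and use Proposition \ref{thin}. In case (i), Lemma \ref{comp} shows that $G_2(G_1\Phi')$ is regular and standard, with symbol $[\Phi'']$. In case (ii), let $S_Y$ be the Fourier--Mukai equivalence of $Y$. Then $(S_Y\Phi)\Psi$ and $(S_YG_2)G_1$ are regular standard transforms with the same symbol.
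\end{proof}

\begin{lem}\label{res}
For every $\delta>0$ there are integral functors $\Theta_0,\dots,\Theta_{2n}$ from $X$ to itself with the following properties, valid after a base change.

\noindent (i) $\Theta_j\sim\Psi_j\Phi$, where $\Psi_j$ is regular and standard and $[\Phi][\Psi_j]\in\Omega_\delta$.

\noindent (ii) The identity functor is a summand of an extension of the $\Theta_j[j]$.

\noindent (iii) There is a morphism $\Theta_0\to\id$ whose cone takes objects with phases $\ge\theta$ to objects with phases $\ge\theta+1-\delta$.
\end{lem}

\begin{proof}
Apply Lemma \ref{gen} to the structure sheaf of $X\times X^\vee$, with $H$ the standard form in our coordinates. Apply it also to the kernel of $\LL_0\to\OO$. Now push everything forward under multiplication by a large integer $k$. This keeps standard bundles regular and divides their forms by $k^2$. Moreover, $[k]_*\OO$ is the sum of $\OO$ and other flat line bundles.

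Let $\Theta_j$ be the transform with kernel $\PP\otimes[k]_*\LL_j$, followed by $S^{-1}$. By Lemma \ref{comp} it is regular and standard, and its symbol tends to $1$ as $k\to\infty$. Take for $\Psi_j$ the universal transform with symbol $[\Theta_j][\Phi]^{-1}$. This gives (i) and (ii).

The kernel of $[k]_*\LL_0\to[k]_*\OO\to\OO$ is a summand of an extension of flat line bundles and nonnegative shifts of standard bundles with small diagonal forms. For each of these bundles, let $\Theta$ be the corresponding functor on $X$. Since $\Phi S^{-1}$ is regular and standard, so is $\Phi\Theta$, and its symbol is close to $[\Phi]$. Now (iii) follows from Lemma \ref{near}(i).
\end{proof}

\begin{prop}\label{hom}
There is a constant $\Delta$, and for every $\delta\in(0,1]$ a constant $K_\delta$, such that for all objects $F$, $F'$ on $X$, over any algebras,
$$h(F,F')\le K_\delta\cdot(\mu_F\times\mu_{F'})\{(\phi,\phi')\ |\ -\delta\le\phi'-\phi\le\Delta\}.$$
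\end{prop}

\begin{proof}
Use Lemma \ref{res} with $\delta/3$. Then
$$h(F,F')\le\sum_jh(\Theta_jF[j],F')\le K\sum_jh(\Phi F[j],\Psi_j^*F').$$
By Lemma \ref{near}(i), $\Psi_j^*\sim G_j\Phi$, where $G_j$ has amplitude $\le\delta/3$. Cut $\Phi F$ and $\Phi F'$ into slices of length $\delta/3$, and apply Proposition \ref{Y}(iii) to each pair of slices.
\end{proof}

In particular, the bifunctor $H^0(F^\vee\otimes F')\otimes U(\MM^{op}\otimes\MM')$ descends to the categories $\ov\CC$, and the same estimate holds there.

\subsection{Truncation with coefficients}

Let $W_1\boxtimes W_2$ be the universal standard bundle of form $0$ on $X\times X^\vee$. Its algebra $\cA$ is commutative. If $\MM$ contains $\cA$ in its center, we have the autoequivalence
$$T_\cA=S^{-1}\circ(\otimes_\cA W_2)\circ S\circ(\otimes_\cA W_1)$$
of $\CC(X,\MM)$. For $F$ over an arbitrary algebra put $TF=T_\cA(F\otimes\cA)$. This is the family of all translates and flat twists of $F$.

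\begin{lem}\label{T}
We have $T\sim\Phi^*\Phi$. The functors $\Phi T_\cA$ and $\Phi$ become isomorphic after base changes of $\MM\otimes\NN$.
\end{lem}

\begin{proof}
Both $ST$ and $(S\Phi^*)\Phi$ are regular standard transforms with symbol $[S]$. This proves the first assertion. Twisting the argument of a universal transform by a flat unitary bundle with central holonomy $(x_\lambda)$ changes its value by the automorphism $u_\lambda\mapsto x_\lambda u_\lambda$ of the coefficient algebra. Apply this to $\Phi$, and to the universal transform equivalent to $\Phi S^{-1}$.
\end{proof}

\begin{defi}
A morphism $F\to Q$ is a {\it $\theta$-truncation of depth} $l$ if it induces an isomorphism $(\Phi F)_{\le\theta}\to(\Phi Q)_{\le\theta}$ and $Q$ has no phases in $(\theta,\theta+l)$.
\end{defi}

This property can be checked after any base change. If $l$ is large, the fiber $P$ of $F\to Q$ fits into a triangle
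$$(\Phi Q)_{>\theta}[-1]\to\Phi P\to(\Phi F)_{>\theta}.$$
So $\mu_P$ is the sum of $\mu_F|_{(\theta,\infty)}$ and a measure supported in $[\theta+l-1,\infty)$.

\begin{prop}\label{step}
For all $\theta$ and $l$, every $F\in\ov\CC(X,\MM)$ has a $\theta$-truncation of depth $l$ after a trace-preserving embedding of $\MM$ into a factor.
\end{prop}

\begin{proof}
It is enough to reach depth $3/4$, since we can then repeat the construction at $\theta+1/2$, $\theta+1$, and so on. We may assume that $\MM$ is a factor. Then $\MM\otimes\NN$ is a factor, so the truncations of $\Phi F$ lie in $\ov\CC(Y,\MM\otimes\NN)$.

Put $F'=TF$. The transform $\Phi T=(\Phi S^{-1})(ST)$ is regular with symbol $[\Phi]$, so it is a base change of $\Phi$. Hence $(\Phi F')_{>\theta}$ is also finitely generated. Take $\delta=1/4$ in Lemma \ref{res}, and let $Q'$ be the cone of the composite
\begin{equation}\label{cover}
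\Psi_0\big((\Phi F')_{>\theta}\big)\to\Psi_0\Phi F'\simeq\Theta_0F'\to F'.
\end{equation}
This involves a base change of the algebras of $\Phi$, $\Psi_0$ and $\Theta_0$ only. Thus $\cA$ remains central, and we can apply $T_\cA^{-1}$ to get a morphism $F\to Q$. By Lemma \ref{T}, it suffices to show that $F'\to Q'$ is a $\theta$-truncation of depth $3/4$.

For this verification we may make a base change after which $\cA$ is no longer central. By Lemma \ref{T}, we may thus assume that $F'$ is a base change of $\Phi^*\Phi F$. Applying $\Phi^*$ to the truncation triangle of $\Phi F$, we get a triangle $F'_+\to F'\to F'_-$. Since $\Phi\Phi^*$ is $t$-exact, $\Phi$ takes it to the truncation triangle of $\Phi F'$. So \eqref{cover} is isomorphic to the composite $\Theta_0F'_+\to F'_+\to F'$. The octahedron axiom gives a triangle
$$\cone(\Theta_0F'_+\to F'_+)\to Q'\to F'_-,$$
compatible with the morphisms from $F'$. Its first term has phases $\ge\theta+3/4$ by Lemma \ref{res}(iii).
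\end{proof}

\subsection{Removing the coefficients}

For $P\in\CC(X,\MM)$, let $\widehat P=P\otimes_\MM L^2(\MM)$. We regard it as a bundle of Hilbert spaces with a flat superconnection, and forget the action of $\MM$. Morphisms of such objects are smooth forms with values in bounded operators, taken up to homotopy.

\begin{lem}\label{spec}
Let $a$ be an endomorphism of $\widehat P$ with compact components, and let $\lambda\ne0$. There are $F\in D(X)$ and morphisms $\iota:F\to\widehat P$, $r:\widehat P\to F$ such that $r\iota=1$, and such that $v=v\iota r$ for every morphism $v$ with $va=\lambda v$.
\end{lem}

\begin{proof}
Let $s$ be the coordinate on $\C^*$. By the finiteness criterion of section \ref{coh}, the cone of $s-a$ is coherent on $X\times\C^*$. Its support projects to an analytic subset of $\C^*$, by Remmert's theorem. This subset contains no large $s$, so it is discrete. Hence, over a small disc around $\lambda$, the cone is killed by some $(s-\lambda)^k$ with $k\geq 1$. So $(s-\lambda)^k=(s-a)b(s)=b'(s)(s-a)$ for some endomorphisms $b,b'$ of the pull-back of $\widehat P$.

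Put $a_0=a-\lambda$, and compare the holomorphic Taylor coefficients at $\lambda$. In the ring $\End(\widehat P)$ we get $a_0^k=-a_0^{k+1}b_k=-b'_ka_0^{k+1}$. By \cite{Dr}, there is an idempotent $e$ commuting with $a_0$ such that $ea_0^k=0$ and $a_0$ is invertible on $1-e$. Then $e$ factors through the cone of $a_0^k$, which is coherent. Since $D(X)$ is idempotent complete, $e=\iota r$ as required. If $va_0=0$, then $v(1-e)=0$.
\end{proof}

\begin{prop}\label{riesz}
Let $E\in D(X)$, and suppose that $\mu_E(\{\theta\})=0$. Then $E$ has a $\theta$-truncation of depth $1$ in $D(X)$.
\end{prop}

\begin{proof}
{\it Step 1: a vanishing}. By Proposition \ref{step}, over some factor $\MM$ there are $\theta$-truncations $E_\MM\to Q$ and $Q\to Q'$, of depths $l$ and $l'$. We choose $l>1$ so that $\theta+l$ exceeds the phases of $E$ by more than $\Delta+2$. We then choose $l'>l$ so that $\theta+l'$ exceeds the phases of $Q$ by more than $3$. Let $P\to P'$ be the fibers of $E_\MM\to Q$ and $E_\MM\to Q'$. We claim that $h(P',Q)=0$.

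Let $\theta'<\theta$. After a further embedding, which does not change $h$, choose a $\theta'$-truncation $Q\to Q''$ of very large depth, with fiber $P''$. Proposition \ref{hom} with small $\delta$ gives $h(P',Q'')=0$. With $\delta=1$ it gives
$$h(P',P'')\le K_1\,m(E)\,\mu_E((\theta',\theta]),$$
because our choices exclude all other pairs of phases. The claim follows on letting $\theta'\to\theta$.

{\it Step 2: a compact endomorphism}. The object $P\oplus P[1]$ comes from $\CC(X,\MM)$. So the composite $P\oplus P[1]\to P\to E_\MM$ is represented by a morphism $u:P_0\to E_\MM$ in $\CC(X,\MM)$. We have $\Phi P_0\in\DD_{>\theta}$, and $H^0_\theta(\Phi u)$ is surjective.

Put $\MM^e=\MM^{op}\otimes\MM$. Consider the exact sequence of right $\MM^e$-modules
$$H^0(P_0^\vee\otimes P_0)\to H^0(P_0^\vee\otimes E_\MM)\to H^0(P_0^\vee\otimes\cone(u)).$$
The element $u\otimes1$ of the middle term comes from $\id_E\in H^0(E_\MM^\vee\otimes E_\MM)$. In $\ov\CC$ the morphism $u$ factors through $P'$, and $E_\MM\to\cone(u)$ factors through $Q$. So by Step 1 the image of $u\otimes 1$ in the last term vanishes over $U(\MM^e)$. It is therefore killed by a non-zero-divisor, and hence by a spectral projection $p\in\MM^e$ with $\|1-p\|_2<1/2$. Lift $(u\otimes1)p$ to $a\in H^0(P_0^\vee\otimes P_0)$.

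The rule $x\otimes y\mapsto(\xi\mapsto y\tr(x\xi))$ identifies $L^2(\MM^e)$ with the Hilbert--Schmidt operators on $L^2(\MM)$. In this way $a$ becomes an endomorphism of $\widehat P_0$ with compact components, $p$ becomes an operator $\widehat p$, and
$$u\circ a=\widehat p\circ u:\ \widehat P_0\to E\otimes L^2(\MM).$$
The operator $\widehat p$ is at distance $<1/2$ from the rank one projector $\widehat1$. So there are $\lambda\ne0$ and a nonzero functional $\varphi=\tr(y\,\cdot)$, with $y\in L^2(\MM)$, such that $\varphi\widehat p=\lambda\varphi$. Then $v=\varphi u:\widehat P_0\to E$ satisfies $va=\lambda v$.

Take $F,\iota,r$ from Lemma \ref{spec}. Let $q:E\to E_1$ be the morphism to the cone of $v\iota:F\to E$. Then $qv=0$. It remains to prove that $\Phi F\in\DD_{>\theta}$ and $H^0_\theta(\Phi q)=0$. By the long exact sequence, these two facts say that $q$ is a $\theta$-truncation of depth $1$.

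{\it Step 3: the phases of $F$ and $E_1$}. For $A,A'\in D(X)$, consider the elements of $\Hom(A,A')\otimes\MM=\Hom(A_\MM,A'_\MM)$ that are killed by $H^i_\theta\Phi$. They form an $\MM$-subbimodule. A finite factor is a central simple algebra, so this subbimodule is $J\otimes\MM$. Here $J\subset\Hom(A,A')$ is the kernel of $H^i_\theta\Phi$, because base change is exact and faithful on hearts.

The complexes of morphisms between $\widehat P_0$ and a coherent object are obtained by tensoring with $L^2(\MM)$ the corresponding $\MM$-linear complexes for $P_0$. The latter are perfect. So $\iota$, $r$, $\varphi$ and a null-homotopy of $qv$ are described by finitely many elements of $L^2(\MM)$. There are projections $e_k\to1$ in $\MM$ whose products with these elements, on either side, are bounded.

We thus get $\MM$-linear morphisms $\iota e_k:F_\MM\to P_0$ and $e_kr:P_0\to F_\MM$. The trace of their composite in $\End(F)\otimes\MM$ tends to $r\iota=1$, so it is invertible for large $k$. For $i>0$ this composite is killed by $H^i_\theta\Phi$, because it factors through $P_0$. Hence its trace is killed too, and $H^i_\theta(\Phi F)=0$.

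Similarly, $qv=0$ gives $(q\otimes e_ky)\circ u=0$, and $e_ky\ne0$ for large $k$. Since $H^0_\theta(\Phi u)$ is surjective, $q\otimes e_ky$ is killed by $H^0_\theta\Phi$. Hence so is $q$.
\end{proof}

\subsection{The stability conditions}

\begin{thm}\label{main}
Let $X$ be a complex torus, $\omega$ a K\"ahler class on $X$, and $B\in H^{1,1}(X,\R)$. There is a Bridgeland stability condition on $D(X)$ with central charge
$$Z(E)=-\int_Xe^{-B-i\omega}\ch(E)$$
and with the following properties.

\noindent (i) $\|\ch(E)\|\le K|Z(E)|$ for all semistable $E$, where $\|\cdot\|$ is any norm on $H^*(X,\R)$.

\noindent (ii) $\dim\Hom(E,E')\le K\,m(E)\,m(E')$ for all $E,E'\in D(X)$.

\noindent (iii) It is invariant under translations and under $\Pic^0(X)$, and all the sheaves $\OO_x$ are stable of phase $1$.
\end{thm}

\begin{proof}
Translations and flat twists change $\Phi$ by an automorphism of $\NN$, so they preserve the measures $\mu_E$. A coherent sheaf is represented by a cohesive module in degrees $[-n,0]$. So by Proposition \ref{Y}(ii) the phases of all coherent sheaves lie in a fixed interval.

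Let $E\in D(X)$, and suppose that $\mu_E(\{\theta\})=0$. Apply Proposition \ref{riesz} at $\theta$, $\theta+1/2$, and so on. We get a $\theta$-truncation $E\to Q$ in $D(X)$ of arbitrarily large depth $l$. By Proposition \ref{hom}, $\Hom(Q,\OO_x[k])=0$ for all $x$ and all $k\in[\theta+K,\theta+l-K]$, with $K$ independent of $l$. Minimal free resolutions show that the cohomology sheaves of $Q$ vanish in the corresponding degrees $-k$.

Let $Q_+\to Q\to Q_-$ be the standard truncation in the middle of this range. For large $l$, the phases of $Q_+$ are greater than $\theta+l/2$, and those of $Q_-$ are smaller. So $\Phi Q_-=(\Phi Q)_{\le\theta}=(\Phi E)_{\le\theta}$. Thus the truncation triangle of $\Phi E$ at $\theta$ comes from a triangle in $D(X)$.

Proposition \ref{hom} gives the inequality (ii). Taking $E'=E$, we see that the masses of nonzero objects of $D(X)$ are bounded below. By the previous paragraph, every $\mu_E$ therefore has finite support. Declare $E$ semistable of phase $\phi$ if $\mu_E$ is supported at $\phi$. Then Harder--Narasimhan filtrations exist. By Proposition \ref{hom} there are no morphisms from a larger phase to a smaller one. By \eqref{charge}, the central charge is the stated one after rescaling.

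For a universal standard bundle $\LL$ of arbitrary form $H$ on $X$, the index theorem and Proposition \ref{hom} give
$$\Big|\int_Xe^{-c_1(H)}\ch(E)\Big|=|\chi(\LL,E)|\le K\,m(E).$$
Finitely many of the classes $e^{-c_1(H)}$ span $\bigoplus H^{p,p}(X,\R)$. This proves (i).

For the stability of points we follow \cite{FLZ}. The divisible group $\Pic^0(X)$ permutes the finitely many stable factors of $\OO_x$, so it fixes each of them. A coherent sheaf fixed by $\Pic^0(X)$ has finite support. Indeed, otherwise we could take determinants on a resolution of a positive-dimensional component of the support, and find that $\Pic^0(X)$ pulls back trivially to it. This is impossible, since some holomorphic $1$-form has a nonzero pull-back. A stable object with finite support is a shift of some $\OO_y$. By translation invariance, all $\OO_x$ are stable of the same phase. Since $Z(\OO_x)=-1$, an even shift of phases makes this phase equal to $1$.
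\end{proof}

\begin{cor}\label{sub}
Let $i:X'\hookrightarrow X$ be a closed analytic subspace of a complex torus. For all $t\gg0$ there is a stability condition on $D(X')$ with central charge $-\int_Xe^{-B-it\omega}\ch(i_*E)$. It satisfies the support property with respect to $\ch\circ i_*$, and all points of $X'$ are stable.
\end{cor}

\begin{proof}
We use the restriction method of \cite{Li}. Let $\Phi_t$ be the transform of section \ref{setup} for $(B,t\omega)$, in fixed coordinates. By Lemma \ref{gen}, after a base change the ideal sheaf $I$ of $X'$ is a summand of an extension of finitely many $\LL_j[j]$, $j\ge0$, with diagonal forms. Tensoring with $\LL_j$ acts on the slopes by a translation. The conjugate of this translation by $[\Phi_t]$ tends to $1$ as $t\to\infty$, because $\im z_j\to\infty$ while $z$ is fixed.

So by Lemma \ref{near}(i), for $t\gg0$ tensoring with $I$ lowers phases by less than $1$. The triangle $E\to i_*i^*E\to E\otimes I[1]$ shows that the monad $i_*i^*$ preserves every $D(X)_{>\theta}$. Its category of modules is $D(X')$. By section \ref{prelim} all the $t$-structures lift to $D(X')$, and hence so do the Harder--Narasimhan filtrations. The remaining assertions follow from Theorem \ref{main}, since $i_*$ is $t$-exact and conservative.
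\end{proof}

\begin{thebibliography}{DHKK}
\bibitem[AP]{AP} D. Abramovich, A. Polishchuk, {\it Sheaves of $t$-structures and valuative criteria for stable complexes}, J. Reine Angew. Math. 590 (2006).
\bibitem[At]{At} M. Atiyah, {\it Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976).
\bibitem[BMS]{BMS} A. Bayer, E. Macr\`i, P. Stellari, {\it The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. 206 (2016).
\bibitem[BBP]{BBP} O. Ben-Bassat, J. Block, T. Pantev, {\it Non-commutative tori and Fourier--Mukai duality}, Compos. Math. 143 (2007).
\bibitem[BSW]{BSW} J.-M. Bismut, S. Shen, Z. Wei, {\it Coherent sheaves, superconnections, and Riemann--Roch--Grothendieck}, Birkh\"auser, 2023.
\bibitem[Bl]{Bl} J. Block, {\it Duality and equivalence of module categories in noncommutative geometry}, arXiv:math/0509284.
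\bibitem[Br1]{Br1} T. Bridgeland, {\it Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).
\bibitem[Br2]{Br2} T. Bridgeland, {\it Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).
\bibitem[DHKK]{DHKK} G. Dimitrov, F. Haiden, L. Katzarkov, M. Kontsevich, {\it Dynamical systems and categories}, Contemp. Math. 621 (2014).
\bibitem[Dr]{Dr} M. Drazin, {\it Pseudo-inverses in associative rings and semigroups}, Amer. Math. Monthly 65 (1958).
\bibitem[FLZ]{FLZ} L. Fu, C. Li, X. Zhao, {\it Stability manifolds of varieties with finite Albanese morphisms}, Trans. Amer. Math. Soc. 375 (2022).
\bibitem[Gr]{Gr} M. Gromov, {\it K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991).
\bibitem[HMS]{HMS} D. Huybrechts, E. Macr\`i, P. Stellari, {\it Stability conditions for generic K3 categories}, Compos. Math. 144 (2008).
\bibitem[Ik]{Ik} A. Ikeda, {\it Mass growth of objects and categorical entropy}, arXiv:1612.00995.
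\bibitem[Ka]{Ka} K. Kawatani, {\it Stability conditions on morphisms in a category}, Kyoto J. Math. 62 (2022).
\bibitem[KLM]{KLM} D. Kussin, H. Lenzing, H. Meltzer, {\it Triangle singularities, ADE-chains, and weighted projective lines}, Adv. Math. 237 (2013).
\bibitem[Li]{Li} C. Li, {\it A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.
\bibitem[L+]{L+} C. Li, Z. Liu, Z. Liu, E. Macr\`i, A. Perry, P. Stellari, X. Zhao, {\it Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.
\bibitem[Liu]{Liu} Y. Liu, {\it Stability conditions on product varieties}, J. Reine Angew. Math. 770 (2021).
\bibitem[Lu]{Lu} W. L\"uck, {\it $L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
\bibitem[MP]{MP} A. Maciocia, D. Piyaratne, {\it Fourier--Mukai transforms and Bridgeland stability conditions on abelian threefolds}, Algebr. Geom. 2 (2015).
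\bibitem[MRR]{MRR} E. Mart\'inez-Romero, A. Rinc\'on-Hidalgo, A. R\"uffer, {\it Bridgeland stability conditions on the category of holomorphic triples over curves}, preprint, 2019.
\bibitem[Me]{Me} S. Meinhardt, {\it Stability conditions on generic complex tori}, arXiv:0708.3053.
\bibitem[MF]{MF} A. Mishchenko, A. Fomenko, {\it The index of elliptic operators over $C^*$-algebras}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).
\bibitem[Mu]{Mu} S. Mukai, {\it Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).
\bibitem[Ne]{Ne} A. Neeman, {\it The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).
\bibitem[Or]{Or} D. Orlov, {\it Derived categories of coherent sheaves and triangulated categories of singularities}, Progr. Math. 270 (2009).
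\bibitem[P]{P} A. Polishchuk, {\it Constant families of $t$-structures on derived categories of coherent sheaves}, Mosc. Math. J. 7 (2007).
\bibitem[P2]{P2} A. Polishchuk, {\it Phases of Lagrangian-invariant objects on abelian varieties}, Kyoto J. Math. 54 (2014).
\bibitem[Sch]{Sch} T. Schick, {\it $L^2$-index theorems, $KK$-theory, and connections}, New York J. Math. 11 (2005).
\bibitem[Ue]{Ue} K. Ueda, {\it Homological mirror symmetry and simple elliptic singularities}, preprint, 2006.
\bibitem[V]{V} C. Voisin, {\it A counterexample to the Hodge conjecture extended to K\"ahler varieties}, Int. Math. Res. Not. (2002).
\end{thebibliography}

\end{document}
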